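# Removable singularities of Bach-flat metrics with finite Weyl energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** An isolated end of a Bach-flat four-manifold is conformally a punctured orbifold ball if and only if it has finite Weyl energy, positive Yamabe constant, zero conformal capacity and finite genus. None of the four conditions can be dropped. In contrast with earlier removable singularity theorems, nothing is assumed about the Ricci tensor. For constant scalar curvature we also weaken the volume bound $\mathrm{Vol}\,B_s\le Cs^4$ to $\mathrm{Vol}\,B_s=o(s^{4-\varepsilon})$ along a sequence of radii, and we prove the corresponding gap theorem at infinity.

## 1. Introduction

### Previous results

Streets [S], extending Tian–Viaclovsky [TV1, TV2], removed point singularities of Bach-flat four-manifolds under four hypotheses:

- $\int|\mathrm{Rm}|^2<\infty$;
- a Sobolev inequality;
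- $\mathrm{Vol}\,B(x,s)\le Cs^4$;
- $b_1<\infty$.

The statement is to be read either with constant scalar curvature or up to conformal change, as the metric $(1+|z|^{3/2})^2g_0$ shows. Here and below, $g_0$ is the Euclidean metric.

Tian–Viaclovsky [TV3] removed the Betti number hypothesis from their volume growth theorem, using an $L^2$ bound on the negative part of the Ricci tensor. Ache–Viaclovsky [AV] obtained the optimal ALE order $2$, and removed $C^0$-orbifold singularities for a large class of equations.

Laurain–Martino [LM] construct conformal extensions when the Bach tensor is only in $L^p$. They assume that the space is topologically a punctured cone, that $\mathrm{Rm}$ is small in $L^2$, and that certain functional inequalities hold. Avalos–Cogo–Royo Abrego [ACR] prove that Bach-flat metrics of class $W^{2,q}$, $q>2$, are conformally smooth. Higher-dimensional Huber theorems such as [CL, MQ] start from a conformal embedding or immersion into a smooth closed manifold.

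All these removability and regularity results assume control of the full curvature tensor. The variational problem behind the Bach equation controls only the Weyl tensor $W$. We give a criterion in which only $W$ is assumed square integrable, and which is necessary as well as sufficient.

### Definitions

An **end** is a connected Riemannian four-manifold $(E,g)$ with nonempty compact boundary and exactly one topological end. The metric is smooth up to $\partial E$ and need not be complete. We write $M=E\setminus\partial E$, and $x\to\infty$ means that $x$ leaves every compact subset of $E$.

A **tail** is a closed connected domain $E'\subset M$ with smooth compact boundary such that $E\setminus E'$ is relatively compact. A tail is again an end.

The **Yamabe constant** is
$$Y(E)=\inf_{0\ne\varphi\in C_c^\infty(M)}\ \|\varphi\|_4^{-2}\int\big(6|\nabla\varphi|^2+R\varphi^2\big).$$

The end is **parabolic**, or has zero conformal capacity (cf. [ZK]), if $\inf\int|\nabla\varphi|^4=0$ for every compact $K\subset E$. The infimum is over compactly supported Lipschitz functions $\varphi:E\to[0,1]$ equal to $1$ on $K$.

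A manifold $M$ has **finite genus** if
$$\gamma=\operatorname{rank}\big(H^1_c(M;\mathbb F)\to H^1(M;\mathbb F)\big)<\infty,$$
where either $\mathbb F=\mathbb Z/2$, or $M$ is orientable and $\mathbb F=\mathbb R$. This holds if $b_1(M;\mathbb F)<\infty$, and it passes to open subsets. An end has finite genus if its interior does.

Finally, $g$ is **removable** if some tail is isometric to a punctured neighbourhood of a point in a smooth Riemannian orbifold. The local model is $\mathbb R^4/\Gamma$, where $\Gamma\subset O(4)$ is finite and acts freely on $S^3$.

### New results

**Theorem A.** *Let $(E,g)$ be a Bach-flat end. Some metric conformal to $g$ is removable if and only if some tail $E'$ satisfies all of the following:*

1. *$\int_{E'}|W|^2<\infty$;*
2. *$Y(E')>0$;*
3. *$E'$ is parabolic;*
4. *$E'$ has finite genus.*

*No three of these conditions imply the fourth.*

To state the metric version, let $r(x)$ be the supremum of the radii of compact balls about $x$ in $M$. This is the distance to the metric boundary of $M$. Call $g$ **$\kappa$-noncollapsed** if $\mathrm{Vol}\,B(x,s)\ge\kappa s^4$ whenever $s<r(x)$. A Sobolev inequality $\|\varphi\|_4\le C_S\|\nabla\varphi\|_2$ for compactly supported $\varphi$ implies this, with $\kappa=\kappa(C_S)$ [TV1, Lemma 6.1].

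Call $g$ **critical** if it has constant scalar curvature and either is Bach-flat or has harmonic curvature. An end is **admissible** if it is critical, is $\kappa$-noncollapsed, has finite genus, and satisfies $\int_E(|W|^2+R^2)<\infty$.

**Theorem B.** *For every $\kappa>0$ there is $\varepsilon=\varepsilon(\kappa)>0$ with the following properties.*

*(a) Let $(E,g)$ be admissible, with $r(x)\to0$ as $x\to\infty$. Then either $g$ itself is removable, or there is $c>0$ such that for every tail $E'$ and all small $s$,*
$$\mathrm{Vol}\big(E'\cap\{r\le s\}\big)\ge c\,s^{4-\varepsilon}.$$

*(b) Let $(X^4,g)$ be complete, noncompact, oriented, critical, scalar-flat and $\kappa$-noncollapsed. Suppose that it has finitely many ends, $b_1(X)<\infty$ and $\int|W|^2<\infty$. Then either $X$ is ALE of order $2$, or $\mathrm{Vol}\,B(o,s)\ge c\,s^{4+\varepsilon}$ for some $c>0$ and all large $s$.*

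Both alternatives occur in each part (§8). In the setting of [S] we obtain the following.

**Corollary C.** *Let $X$ be a locally compact length space with $b_1(X)<\infty$. Suppose that $B(x,1)\setminus\{x\}$ is a connected oriented Bach-flat four-manifold satisfying a Sobolev inequality, and that*
$$\int\big(|W|^2+R_-^2\big)<\infty,\qquad \liminf_{s\to0}s^{-4}\,\mathrm{Vol}\,B(x,s)<\infty .$$
*Then it has finitely many ends at $x$, and each is removable after a conformal change. If $R$ is constant, no conformal change is needed. The same holds without orientability if $b_1$ is taken with $\mathbb Z/2$ coefficients.*

We also obtain a four-dimensional Huber theorem.

**Corollary D.** *Let $(X^4,g)$ be complete, oriented and Bach-flat, with finitely many ends, $b_1(X)<\infty$ and $\int|W|^2<\infty$. Suppose that the Yamabe constant is positive outside a compact set, and that $\mathrm{Vol}\,B(o,s)=O(s^4\log^3s)$. Then $X$ is conformal to a compact Bach-flat orbifold with finitely many points removed. The exponent $3$ is sharp.*

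### Method

The new step is to prove that $\int|\mathrm{Rm}|^2$ is finite and that the singularity is conical. The last step, from a $C^0$ cone to a smooth orbifold, is quoted from [AV].

We rescale $g$ by its curvature scale $\rho$ and obtain a complete metric of bounded geometry. In this metric, Chern–Gauss–Bonnet bounds the curved part of a domain by the size of its boundary. In flat regions $\rho^{-2}$ is subharmonic, and it is harmonic only on cones. Together these facts give a linear isoperimetric inequality unless conical necks occur. That inequality is incompatible with parabolicity.

The scheme is modelled on Ahlfors' length–area method. Combining chopping with Chern–Gauss–Bonnet goes back to Cheeger–Gromov; see [CT, O] for the Einstein case. The passage to a graph follows Kanai [K]. The invariant $\gamma$ appears in an argument of Carron in [TV3].

## 2. Quoted results

Critical metrics satisfy an equation $\Delta\mathrm{Ric}=\mathrm{Rm}*\mathrm{Ric}$. Besides standard comparison and compactness theory, we use the following.

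**(R1)** [TV3, Theorem 1.2]. Let $g$ be critical and $\kappa$-noncollapsed, and let $s<r(x)/2$. If $\|\mathrm{Rm}\|_{L^2(B(x,s))}$ is small enough in terms of $\kappa$, then
$$\sup_{B(x,s/2)}|\nabla^k\mathrm{Rm}|\le C_k(\kappa)\,s^{-2-k}\|\mathrm{Rm}\|_{L^2(B(x,s))}.$$

**(R2)** [AV, §1]. Let $g$ be a critical metric on a punctured ball in $\mathbb R^4/\Gamma$. If $\partial^k(g-g_0)=o(|z|^{-k})$ as $z\to0$ for all $k\ge0$, then $g$ is removable. Also, a scalar-flat critical metric that is ALE of order $0$ is ALE of order $2$.

**(R3)** [TV3, Theorem 2.4 and the proof of Theorem 2.3]. Let $X$ be complete and $\kappa$-noncollapsed, with $|\mathrm{Rm}|=o(d(o,\cdot)^{-2})$. If $H^1_c(X;\mathbb R)\to H^1(X;\mathbb R)$ has finite rank, then $X$ is ALE of order $0$.

**(R4)** [CG]. Let $(M,h)$ be complete with $|\sec|\le1$. Let $Z\subset M$ be compact, with $1$-neighbourhood $Z_1$. There is a compact smooth domain $F$ with $Z\subset F\subset Z_1$ and
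$$|\mathrm{II}_{\partial F}|\le C,\qquad \mathrm{Area}(\partial F)\le C\,\mathrm{Vol}(Z_1\setminus Z),$$
where $C$ depends only on the dimension.

We also use an elementary test for parabolicity.

**(P)** Let $\varphi_k:E\to[0,1]$ be compactly supported Lipschitz functions, eventually equal to $1$ on any given compact set. Suppose that their gradients have essentially disjoint supports and that $\int|\nabla\varphi_k|^4\le Ck$. Then $E$ is parabolic.

To see this, put $\Lambda=\sum_{k=m}^nk^{-1}$ and $\varphi=\Lambda^{-1}\sum_{k=m}^nk^{-1}\varphi_k$. Then $\int|\nabla\varphi|^4\le C\Lambda^{-3}$, which tends to $0$ as $n\to\infty$.

## 3. The curvature scale

In §§3–6, $(E,g)$ is an admissible end. Constants $c,C$ depend only on $\kappa$ unless stated otherwise. Constants $C'$ may depend on $(E,g)$.

On $M$ define
$$\rho(x)=\min\Big\{r(x),\ \inf_{y\in M}\big(d(x,y)+|\mathrm{Rm}|(y)^{-1/2}\big)\Big\}.$$
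This function is positive, finite and $1$-Lipschitz, and $\rho^2|\mathrm{Rm}|\le1$. Call $y$ a **contact point** if $\rho(y)^2|\mathrm{Rm}|(y)=1$.

**Lemma 1.** *From each $x\in M$ there is a unit speed geodesic $\alpha$ with $\rho(\alpha(t))=\rho(x)-t$ which either ends at a contact point (possibly $x$) or is defined on $[0,\rho(x))$.*

We call $\alpha$ a **descent geodesic**.

*Proof.* Suppose $\rho(x)=r(x)$. The local Hopf–Rinow theorem gives an inextendible geodesic of length $r(x)$ from $x$. Along it, $\rho(\alpha(t))\le r(\alpha(t))\le\rho(x)-t$.

Suppose $\rho(x)<r(x)$. Then the infimum is attained at some $y$, and there is a minimizing geodesic from $x$ to $y$. Testing the infimum with $y$ gives $\rho(\alpha(t))\le\rho(x)-t$.

In both cases the Lipschitz bound gives equality. In the second case, equality at $y$ says that $y$ is a contact point. ∎

On $B(x,\rho(x)/2)$ we have $|\mathrm{Rm}|\le4\rho(x)^{-2}$. Noncollapsing, together with (R1) on a ball of radius $c\rho(x)$, gives
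$$\mathrm{inj}\ge c\rho,\qquad|\nabla^k\mathrm{Rm}|\le C_k\rho^{-2-k}.\tag{1}$$
Consequently, for $\theta\in(0,1]$ there is $e(\theta)=e(\theta,\kappa)\in(0,1)$ such that
$$\rho(y)^2|\mathrm{Rm}|(y)\ge\theta\quad\Longrightarrow\quad\int_{B(y,\rho(y)/2)}|\mathrm{Rm}|^2\ge e(\theta).\tag{2}$$

Choose balls $B(y_j,c\rho(y_j))$ with bounded overlap whose concentric half-size balls cover $M$. Summing radial bump functions on them with weights $\rho(y_j)$ gives a smooth function $\sigma$ with
$$c\rho\le\sigma\le C\rho,\qquad|\nabla^k\sigma|\le C_k\rho^{1-k}.$$

Put $h=\sigma^{-2}g$. By (1), its curvature and all covariant derivatives are bounded, and its injectivity radius is bounded below. Multiplying $\sigma$ by a constant, we arrange $|\sec_h|\le1$.

The metric $h$ is complete on $M$. Indeed, along a curve of finite $h$-length, $\log\rho$ is bounded. The curve therefore has finite $g$-length and stays in a set $\{r\ge r_0\}$ with $r_0>0$, so it converges in $M$. In particular, if $x_i\to\infty$, then points at bounded $h$-distance from $x_i$ also tend to infinity.

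**Limits.** Let $x_i$ be points in admissible ends with the same $\kappa$. A subsequence of $(M_i,h_i,x_i)$ converges smoothly to a complete pointed manifold $N$. After passing to a further subsequence, $\rho_i(x_i)^{-2}g_i$ converges smoothly, and $\rho_i/\rho_i(x_i)$ converges locally uniformly.

We write the result as $(N,g,\rho)$ and call it a **limit**. On it, $\rho$ is $1$-Lipschitz and $\rho^{-2}g$ is complete. A **cone** is $\big((\mathbb R^4\setminus0)/\Gamma,\ g_0,\ |z|\big)$, with $\Gamma\subset O(4)$ finite and acting freely on $S^3$.

**Lemma 2.** *If a limit $(N,g,\rho)$ is flat, then $\Delta\rho^{-2}$ is a nonnegative measure. If this measure vanishes, the limit is a cone.*

*Proof.* The part of a descent geodesic along which $\rho$ drops by a fixed factor has bounded $h$-length. Since the limit is flat, contact points leave every $h$-bounded neighbourhood of the base points. So descent geodesics pass to the limit. Thus each $x\in N$ has a geodesic $\alpha$ with $\rho(\alpha(t))=\rho(x)-t$ for all $t<\rho(x)$. In particular, $|\nabla\rho|=1$ almost everywhere.

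Develop a neighbourhood of $\alpha([0,t])$ into $\mathbb R^4$. For $z$ near $x$,
$$\rho(z)\le\rho(x)-t+|z-\alpha(t)|,$$
with equality at $x$. At $x$, the square of the right side has Hessian at most $2(\rho(x)/t)g$. Letting $t\to\rho(x)$ shows that $\mathrm{Hess}\,\rho^2\le2g$ in the barrier sense. Hence $\rho^2-|z|^2$ is concave in local Euclidean coordinates, and
$$\Delta\rho^{-2}=\rho^{-4}(8-\Delta\rho^2)\ge0.$$

If equality holds, then $\rho^2-|z|^2$ is concave and harmonic, hence affine. So locally $\rho^2=|z-a|^2+b$, and $|\nabla\rho|=1$ forces $b=0$.

The developing map of the universal cover $\widetilde N$ can therefore be chosen with $\rho=|z|$. It is a local isometry from the complete manifold $(\widetilde N,\rho^{-2}g)$ to the simply connected cylinder $(\mathbb R^4\setminus0,|z|^{-2}g_0)$. Hence it is an isometry. The deck group is a discrete subgroup of $O(4)$ acting freely. ∎

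**Definition.** Let $0<\delta\le1/100$. A point $x$ is a **$\delta$-neck point** if there is an embedding $\Phi$ into $M$ of the annulus $\{\delta\le|z|\le\delta^{-1}\}/\Gamma$ of some cone, such that $x\in\Sigma_x:=\Phi(\{|z|=1\})$ and
$$|z|^k\big|\partial^k\big(\rho(x)^{-2}\Phi^*g-g_0\big)\big|<\delta\quad(0\le k\le\delta^{-1}),\qquad\Big|\frac{\rho\circ\Phi}{\rho(x)|z|}-1\Big|<\delta.$$

We call $|z|<1$ the inner side of the neck and $|z|>1$ the outer side. Noncollapsing gives $|\Gamma|\le C$. The set $\Phi(\{1/2\le|z|\le2\})$ has $h$-diameter at most $C$. If a limit along $x_i$ is a cone, then for each $\delta$, $x_i$ is a $\delta$-neck point for all large $i$.

## 4. Chern–Gauss–Bonnet and necks

For a compact smooth domain $F\subset M$, the Chern–Gauss–Bonnet formula can be written as
$$\int_F|\mathrm{Rm}|^2=\int_F\big(2|W|^2+\tfrac13R^2\big)+32\pi^2\big(\beta(F)-\chi(F)\big).\tag{3}$$
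Here $\beta(F)$ is an integral over $\partial F$ whose integrand is bounded by $C(|\mathrm{Rm}||\mathrm{II}|+|\mathrm{II}|^3)$. For a flat metric the integrand is $\det\mathrm{II}/2\pi^2$.

We need a lower bound for $\chi(F)$. With coefficients in $\mathbb F$, the map $H^1(F,\partial F)\to H^1(F)$ factors through $H^1_c(M)\to H^1(M)$. So it has rank at most $\gamma$. The exact sequence of the pair and Poincaré–Lefschetz duality give
$$b_1(F)\le\gamma+b_1(\partial F),\qquad b_3(F)=\dim H^1(F,\partial F)\le\gamma+b_0(\partial F).$$
Since $\chi\ge-b_1-b_3$, formula (3) yields
$$\int_F|\mathrm{Rm}|^2\le C'+32\pi^2\big(|\beta(F)|+b_0(\partial F)+b_1(\partial F)\big),\tag{4}$$
with $C'$ independent of $F$.

**Lemma 3.** *There are $\delta_0=\delta_0(\kappa)>0$ and a tail $E_0$ with the following property. For each $\delta_0$-neck point $x\in E_0$, the hypersurface $\Sigma_x$ cuts $E$ into a tail and a compact domain $K_x\supset\partial E$.*

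*Proof.* Finitely many loops detect all nonzero classes in the image of $H^1_c(M)\to H^1(M)$. Choose a compact connected set $K$ containing these loops and $\partial E$, so large that
$$\int_{E\setminus K}\big(2|W|^2+\tfrac13R^2\big)<e(1)/2.$$
Every class with compact support in $E\setminus K$ then vanishes in $H^1(M)$. Choose $E_0$ so that $\Sigma=\Sigma_x$ misses $K$ whenever $x\in E_0$.

The class dual to $\Sigma$ vanishes, so $\Sigma$ separates $E$. Let $D$ be the closed side not containing $K$. Since $E$ has one end, it suffices to show that $D$ is noncompact. Suppose that it is compact.

The map $H^1(D,\Sigma)\to H^1(M)$ is zero by the choice of $K$. It is also injective, because $M\setminus\operatorname{int}D$ is connected. Hence $H^1(D,\Sigma;\mathbb F)=0$, and by duality $H_3(D;\mathbb F)=0$. Both groups then vanish over $\mathbb Q$. Since $b_1(\Sigma;\mathbb Q)=0$, we also get $b_1(D;\mathbb Q)=0$. Therefore $\chi(D)\ge1$.

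We have $\beta(D)=\pm|\Gamma|^{-1}+O(\delta_0)$, with the plus sign when $D$ lies on the inner side. For small $\delta_0$, the minus sign makes the right side of (3) negative. So $D$ lies on the inner side, and for small $\delta_0$,
$$\int_D|\mathrm{Rm}|^2\le e(1)/2+C\delta_0<e(1).$$

Let $y$ minimize $\rho$ on $D$. Then $\rho(y)\le2\delta_0\rho(x)$, whereas $\rho\ge\rho(x)/2$ on $\Sigma$. Hence $B(y,\rho(y)/2)\subset D$. By Lemma 1, an interior minimum of $\rho$ is a contact point. This contradicts (2). ∎

**Lemma 4.** *If every tail contains a $\delta_0$-neck point, then $E$ is parabolic, $\int_E|\mathrm{Rm}|^2<\infty$, and $\rho^2|\mathrm{Rm}|\to0$ at infinity.*

*Proof.* Choose $\delta_0$-neck points $x_k\to\infty$ whose annuli $\Phi_k(\{1/2\le|z|\le2\})$ are disjoint. Each compact set lies in $K_{x_k}$ for all large $k$. Cutoff functions across these annuli have bounded $\int|\nabla\varphi_k|^4$, so (P) gives parabolicity.

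Apply (4) to $F=E_0\cap K_{x_k}$. Its boundary is $\partial E_0\cup\Sigma_{x_k}$, so the right side is bounded independently of $k$. This proves that the curvature is in $L^2$. The last assertion follows from (2). ∎

## 5. Ends without necks

**Proposition 5.** *Suppose that some tail contains no $\delta$-neck point. Then there are a tail $E'$ and constants $H=H(\delta,\kappa)$ and $C'$ such that*
$$\int\varphi^4\rho^{-4}\,dv_g\le H\int|\nabla\varphi|^4\,dv_g+C'\tag{5}$$
*for all Lipschitz $\varphi:E\to[0,1]$ with compact support in $E'$. In particular, $E$ is not parabolic.*

*Proof.* In this proof, constants may also depend on $\delta$.

Choose a maximal $1$-separated set $\{x_a\}$ in $(M,h)$. Join $a\ne b$ by an edge, written $a\sim b$, if $d_h(x_a,x_b)\le5$. This graph is connected and has bounded degree. Let $B_L(a)$ be the graph ball of radius $L$, and let $n(L)$ be a uniform bound for its cardinality. For a finite vertex set $S$, let $\partial S$ be the set of edges leaving $S$.

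Take a partition of unity $\psi_a$, supported in $B_h(x_a,2)$, with uniformly bounded $h$-derivatives of each order. Define the scale-invariant quantities
$$e_a=\int\psi_a|\mathrm{Rm}|^2dv_g,\qquad t_a=\tfrac12\int\rho^{-2}\Delta_g\psi_a\,dv_g=\int\rho^{-3}\langle\nabla\rho,\nabla\psi_a\rangle\,dv_g.$$
They satisfy $0\le e_a\le C$ and $|t_a|\le C$.

**Step 1: two boundary estimates.** For every finite $S$,
$$\sum_St_a\le C|\partial S|,\qquad\sum_Se_a\le C|\partial S|+C'.\tag{6}$$

The gradient of $\sum_S\psi_a$ is $h$-bounded. It vanishes except where the supports of some $\psi_a$ with $a\in S$ and some $\psi_b$ with $b\notin S$ meet. That set has $h$-volume at most $C|\partial S|$, which proves the first estimate.

For the second, apply (R4) to $Z=\bigcup_S\overline B_h(x_a,2)$. A point of $Z_1\setminus Z$ is within distance $3$ of some $x_a$ with $a\in S$, and within distance $1$ of some $x_b$ with $b\notin S$. Thus $\mathrm{Area}_h(\partial F)\le C|\partial S|$.

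With respect to $g$ we have $|\mathrm{II}|\le C/\rho$ on $\partial F$, so $|\beta(F)|\le C\,\mathrm{Area}_h(\partial F)$.

In the metric induced by $h$, $\partial F$ has bounded curvature by the Gauss equation. Its geodesics have bounded geodesic curvature in $(M,h)$, so it has no short geodesic loops. Its injectivity radius is therefore bounded below. The nerve of a cover by convex balls of a fixed small radius, with bounded overlap, shows that its Betti numbers are at most $C\,\mathrm{Area}_h(\partial F)$. Now (4) gives the second estimate.

**Step 2: two local estimates.** For every $\eta>0$ there is $A=A(\eta,\kappa)$ such that, for all $a$,
$$t_a\ge-\eta-A\sum_{b\in B_A(a)}e_b.\tag{7}$$
There is also $L=L(\delta,\kappa)$ such that, whenever $x_a$ is not a $\delta$-neck point,
$$\sum_{b\in B_L(a)}\big(|t_b|+e_b\big)\ge 1/L.\tag{8}$$

Suppose (7) fails with $A=i$ at a vertex $a_i$, for $i=1,2,\dots$, in admissible ends with the same $\kappa$. Since $|t_{a_i}|\le C$, we get $\sum_{B_i(a_i)}e_b\le C/i$. Pass to a limit along $x_{a_i}$ in which the partitions of unity also converge. The limit is flat. Lemma 2 gives $\lim t_{a_i}\ge0$, contradicting $t_{a_i}<-\eta$.

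Suppose (8) fails with $L=i$ at vertices $a_i$. The corresponding limit is again flat. The nonnegative measure $\Delta\rho^{-2}$ annihilates every member of the limiting partition of unity, so it vanishes. By Lemma 2 the limit is a cone. Hence $x_{a_i}$ is a $\delta$-neck point for large $i$, a contradiction.

**Step 3: an isoperimetric inequality.** At most $n(l)|\partial S|$ vertices outside $S$ lie within distance $l$ of $S$. So for any bounded function $q\ge0$ on the vertices,
$$\sum_{a\in S}\sum_{b\in B_l(a)}q_b\le n(l)\sum_Sq_a+n(l)^2(\sup q)|\partial S|.\tag{9}$$

Suppose that no $x_a$ with $a\in S$ is a $\delta$-neck point. Summing (8) and using (9) gives
$$|S|\le Ln(L)\sum_S\big(|t_a|+e_a\big)+C|\partial S|.$$
By (7), $|t_a|\le t_a+2\eta+2A\sum_{B_A(a)}e_b$. Together with (6) and (9), this gives
$$\sum_S\big(|t_a|+e_a\big)\le2\eta|S|+C(\eta)|\partial S|+C'(\eta).$$
Choose $\eta=1/(4Ln(L))$ and absorb the term in $|S|$. We obtain
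$$|S|\le C|\partial S|+C'.\tag{10}$$

**Step 4: the Hardy inequality.** Choose a tail $E'$ whose $h$-neighbourhood of radius $2$ contains no $\delta$-neck point. Given $\varphi$ as in the statement, let $f_a\in[0,1]$ be its mean over $B_h(x_a,1)$.

Apply (10) to $S=\{a:f_a^4>t\}$ and integrate over $t\in(0,1)$. With Hölder's inequality this gives
$$\sum f_a^4\le C\sum_{a\sim b}|f_a^4-f_b^4|+C'\le C\Big(\sum f_a^4\Big)^{3/4}\Big(\sum_{a\sim b}|f_a-f_b|^4\Big)^{1/4}+C'.$$
By Young's inequality, $\sum f_a^4\le C\sum_{a\sim b}|f_a-f_b|^4+C'$.

The local Poincaré inequality in bounded geometry gives
$$\sum_{a\sim b}|f_a-f_b|^4+\sum_a\int_{B_h(x_a,1)}|\varphi-f_a|^4dv_h\le C\int|\nabla\varphi|_h^4\,dv_h.$$
The last integral is conformally invariant, and $dv_h$ is comparable to $\rho^{-4}dv_g$. This proves (5).

Finally, suppose that $E$ is parabolic. Take compactly supported cutoffs $\varphi_k\to1$ with $\int|\nabla\varphi_k|^4\to0$. Fix a smooth $\zeta:E\to[0,1]$ supported in $E'$ and equal to $1$ on a smaller tail. Applying (5) to $\zeta\varphi_k$ and using Fatou's lemma, we find that this tail has finite $h$-volume. But it contains infinitely many disjoint unit $h$-balls, a contradiction. ∎

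## 6. Ends with necks

**Proposition 6.** *Let $(E,g)$ be admissible and parabolic, with $\rho\to0$ at infinity. Then $g$ is removable.*

*Proof.* By Proposition 5, every tail contains $\delta$-neck points for every $\delta$. By Lemma 4, $\rho^2|\mathrm{Rm}|\to0$ at infinity.

Choose a tail $E_1\subset E_0$ without contact points, and put
$$U=\{x\in E_1:\rho(x)<\min_{\partial E_1}\rho\}.$$
A descent geodesic from a point of $U$ stays in $U$ and tends to infinity.

**Step 1: the position of a neck.** Let $x\in U$ be a $\delta$-neck point, with $\delta\le\delta_0$. Since $\rho$ decreases along the descent geodesic from $x$, that geodesic leaves the neck through the inner boundary and never returns to $\Sigma_x$. So the inner side of $\Sigma_x$ is the tail, and $K_x$ is the outer side.

The descent geodesic from any $y\in U\cap K_x$ must cross $\Sigma_x$. With the Lipschitz bound, this gives
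$$d(y,\Sigma_x)+\tfrac12\rho(x)\le\rho(y)\le d(y,\Sigma_x)+2\rho(x).\tag{11}$$
If such a point $y$ lies outside the neck, the geodesic also crosses the outer boundary of the neck. In that case
$$\rho(y)\ge\rho(x)/(2\delta).\tag{12}$$

**Step 2: for each $\delta\le\delta_0$, every point of some tail is a $\delta$-neck point.**

Call a point *bad* if it is not a $\delta$-neck point, and suppose that there are bad points $y_i\to\infty$. Choose $\delta_i$-neck points $x_i\in U$, with $\delta_i\to0$, so far out that $y_i\in K_{x_i}$.

Let $m_i$ be the infimum of $\rho$ over the bad points of $U\cap K_{x_i}$. It is positive by (11). Choose a bad point $w_i\in U\cap K_{x_i}$ with $\rho(w_i)\le2m_i$. Then $\rho(w_i)\le2\rho(y_i)\to0$, so $w_i\to\infty$.

We claim that $\rho(w_i)/\rho(x_i)\to\infty$. Otherwise, by (12), a subsequence of the $w_i$ lies in the necks of the $x_i$, with $1\le|z|$ bounded. Rescaling those charts shows that $w_i$ is not bad for large $i$.

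Fix a small $t\in(0,1/4)$, to be chosen in terms of $\delta$. Let $v_i$ be the point on a descent geodesic from $w_i$ where $\rho(v_i)=t\rho(w_i)$. For large $i$ the geodesic has not yet reached $\Sigma_{x_i}$, so $v_i\in U\cap K_{x_i}$. Since $\rho(v_i)<m_i$, the point $v_i$ is a $\delta$-neck point. Following the geodesic backwards, along which $\rho$ increases, shows that $w_i$ lies on the outer side of $\Sigma_{v_i}$.

Pass to a limit $(N,g,\rho)$ along $w_i$, with base point $w$. It is flat. The necks at $v_i$ stay at bounded $h$-distance from $w_i$, and their groups have bounded order. Along a subsequence their charts converge in $C^3$. So $\Sigma_{v_i}$ converges to a strictly convex hypersurface $\Sigma\cong S^3/\Gamma$ of diameter at most $Ct$.

The hypersurface $\Sigma$ separates $N$, since each $\Sigma_{v_i}$ separates $M$. Let $N^+\ni w$ be its closed outer side. From (11) we get
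$$d(\cdot,\Sigma)+t/2\le\rho\le d(\cdot,\Sigma)+2t\quad\text{on }N^+.\tag{13}$$
Here the lower bound passes to the limit because the descent segments have bounded $h$-length, and the upper bound is the Lipschitz bound in $N$.

Since $\rho^{-2}g$ is complete and $\rho\ge t/2$ on $N^+$, the manifold with boundary $(N^+,g)$ is complete. It is noncompact: otherwise $K_{v_i}$ would lie within bounded $h$-distance of $w_i$, although it contains $\partial E$. For $y\in N^+$ far from $\Sigma$, the ball $B(y,\rho(y)/4)$ lies in $N^+$ and has volume at least $c\rho(y)^4$. By (13), $N^+$ has at least Euclidean volume growth.

We now cap off $N^+$. The developing map immerses $\widetilde\Sigma=S^3$ as a strictly convex hypersurface of $\mathbb R^4$. By Hadamard's theorem it is embedded and bounds a convex body $Q$, of diameter at most $Ct$. The group $\Gamma$ acts on $Q$ by Euclidean isometries. It fixes the centroid and acts freely on $\partial Q$, so it acts freely away from the centroid.

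Gluing $Q/\Gamma$ to $N^+$ gives a complete flat orbifold with at most one singular point. Such an orbifold is $\mathbb R^4/G$ for a discrete group $G$ of isometries [R, §13.3]. If $G$ has at least $m$ elements, the asymptotic volume ratio of the quotient is at most $1/m$. So $G$ is finite.

We may therefore take $G\subset O(4)$, acting freely on $S^3$, with the origin lying in the cap. By (13), $N^+$ contains $\{|z|>Ct\}/G$ isometrically, and on this set
$$\big|\rho-|z|\big|\le Ct.$$
In particular $|z(w)|=1+O(t)$. Take $t$ much smaller than $\delta^2$, and rescale the chart so that $|z(w)|=1$. Then $w$ satisfies the strict inequalities defining a $\delta$-neck point. So does $w_i$ for large $i$, a contradiction.

**Step 3: necks contain entire level sets of $\rho$.** Let $T$ be a tail consisting of $\delta_0$-neck points, and let $y$ maximize $\rho$ on $T$. In the neck at $y$, take the radial segment from $y$ to $|z|=2$. Along it $\rho\ge\rho(y)/2$, and at its endpoint $\rho>\rho(y)$. So it meets $\partial T$, and
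$$\max_T\rho\le2\max_{\partial T}\rho.$$

Apply this to the tail beyond the inner boundary of a $\delta$-neck at a point $x$ far out. There $\rho\le4\delta\rho(x)$. Together with (12), this shows that the neck contains every $y\in U$ with $4\delta<\rho(y)/\rho(x)<1/(2\delta)$.

**Step 4: coordinates.** We glue the neck charts as in [BKN]. For large $j$ choose a point of $U$ with $\rho=2^{-j}$. By Step 2, rescaling its neck chart gives an embedding $\Psi_j$ of $\{2^{-j-5}\le|z|\le2^{-j+5}\}/\Gamma_j$ such that, as $j\to\infty$,
$$|z|^k\partial^k(\Psi_j^*g-g_0)\to0\ \text{ for every }k,\qquad\rho\circ\Psi_j/|z|\to1.$$

By Step 3, $\tau_j=\Psi_{j+1}^{-1}\circ\Psi_j$ is defined on $\{2^{-j-2}\le|z|\le2^{-j+2}\}/\Gamma_j$. The groups $\Gamma_j$ have bounded order, so they lie in finitely many conjugacy classes in $O(4)$. After rescaling, any subsequence of the $\tau_j$ has a further subsequence converging smoothly to an isometry of annuli that preserves $|z|$. Such an isometry is induced by an element of $O(4)$.

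Composing the charts successively with elements of $O(4)$, we may therefore assume that $\Gamma_j=\Gamma$ for large $j$, and that the rescaled $\tau_j$ converge smoothly to the identity.

Lift $\tau_j$ to an equivariant map close to the identity. On $2^{-j-1}\le|z|\le2^{-j}$ set
$$\Psi(z)=\Psi_{j+1}\big(z+\xi(2^j|z|)(\tau_j(z)-z)\big),$$
where $\xi$ is a fixed cutoff equal to $0$ near $1/2$ and to $1$ near $1$. This maps the shell diffeomorphically onto the region between two consecutive central hypersurfaces, and the maps on adjacent shells agree near their common boundary.

Thus $\Psi$ is a diffeomorphism from a punctured ball in $\mathbb R^4/\Gamma$ onto a tail, with $\partial^k(\Psi^*g-g_0)=o(|z|^{-k})$ for all $k$. Now (R2) shows that $g$ is removable. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** The four conditions are conformally invariant, and they hold on a small punctured orbifold ball. Indeed, condition 1 is clear, condition 2 follows from the Euclidean Sobolev inequality, condition 3 follows from (P), and condition 4 holds because the topology is finite.

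Conversely, replace $E$ by a tail satisfying conditions 1–4. Let $L=-6\Delta+R$, and fix $f\in C_c^\infty(M)$ with $f\ge0$ and $f\not\equiv0$. Take an exhaustion of $M$ by connected smooth relatively compact domains containing the support of $f$.

Since $Y=Y(E)>0$, the Dirichlet problems $Lu_j=f$ on these domains have positive solutions, increasing in $j$. They satisfy
$$Y\|u_j\|_4^2\le\int fu_j\le\|f\|_{4/3}\|u_j\|_4.$$
So they converge to a smooth positive function $u\in L^4$ with $Lu=f$.

On a tail disjoint from the support of $f$, the metric $\hat g=u^2g$ is Bach-flat and scalar-flat, and it has finite volume. By conformal invariance it satisfies $Y\|\varphi\|_4^2\le6\|\nabla\varphi\|_2^2$, so it is noncollapsed. This tail is therefore admissible and parabolic.

For $\hat g$, the balls $B(x,\rho(x)/2)$ have volume at least $c\rho(x)^4$, and they leave every compact set as $x\to\infty$. Finite volume forces $\rho\to0$. By Proposition 6, $\hat g$ is removable.

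The independence of the four conditions is shown in §8. ∎

**Proof of Theorem B.** Let $H=H(\delta_0(\kappa),\kappa)$, and define $\varepsilon$ by $2^\varepsilon=1+1/(32H)$.

(a) Suppose that every tail contains a $\delta_0$-neck point. Then $E$ is parabolic by Lemma 4. Since $\rho\le r\to0$, Proposition 6 shows that $g$ is removable.

Otherwise (5) holds on a tail $E'$. Fix a cutoff $\zeta$ supported in $E'$ and equal to $1$ on a smaller tail $E''$. Put
$$m(s)=\int_{E''\cap\{r>s\}}r^{-4}\,dv_g.$$
This is finite because $r\to0$ at infinity. The function $r$ takes every small value on $E''$, and each ball $B(x,r(x)/2)$ contributes at least $c$ to $\int r^{-4}$. Hence $m(s)\to\infty$ as $s\to0$.

Apply (5) to $\varphi=\zeta\min\{1,(2r/s-1)_+\}$ and use $\rho\le r$. For small $s$ this gives
$$m(s)\le16H\big(m(s/2)-m(s)\big)+C'.$$
So $m(s/2)-m(s)\ge m(s)/(32H)$ for small $s$. Iterating gives $m(s)\ge c's^{-\varepsilon}$ for some $c'>0$. Therefore
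$$\mathrm{Vol}\big(E''\cap\{s/2<r\le s\}\big)\ge(s/2)^4\big(m(s/2)-m(s)\big)\ge c''s^{4-\varepsilon}.$$
For small $s$, this set lies in any given tail.

(b) Outside a compact set containing $o$, the manifold $X$ is a finite union of admissible ends. Suppose that each has $\delta_0$-neck points in every tail. Then $\mathrm{Rm}\in L^2(X)$ by Lemma 4, and (R1) gives $|\mathrm{Rm}|=o(d^{-2})$, where $d=d(o,\cdot)$. By (R3) and (R2), $X$ is ALE of order $2$.

Otherwise (5) holds on some end, and there $\rho\le d$. Repeat the argument of (a) with
$$m(s)=\int_{E''\cap\{d<s\}}d^{-4}\,dv_g,\qquad\varphi=\zeta\min\{1,(2-d/s)_+\}.$$
Noncollapsing gives $m(s)\to\infty$, and (5) gives $m(s)\le16H(m(2s)-m(s))+C'$. As before, $\mathrm{Vol}\,B(o,2s)\ge c's^{4+\varepsilon}$ for large $s$. ∎

**Proof of Corollary C.** Write $P=B(x,1)\setminus\{x\}$. Choose radii $s_k$ with $s_{k+1}<s_k/2$ and $\mathrm{Vol}\,B(x,s_k)\le Vs_k^4$.

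Suppose that $P$ has at least $m$ ends at $x$. For large $k$, each of them contains a ball of radius $s_k/4$ centred at distance $s_k/2$ from $x$, and these balls are disjoint. So $m\kappa4^{-4}\le V$, and there are finitely many ends at $x$.

Each of these ends satisfies the conditions of Theorem A:

- The Weyl energy is finite by assumption.
- Near $x$ we have $\|R_-\|_2<6C_S^{-2}$, so Hölder's inequality gives $Y>0$.
- Cutoffs on the annuli $s_k/2\le d(x,\cdot)\le s_k$ and (P) give parabolicity.
- By excision, $H^1_c(P)\to H^1(P)$ factors through $H^1(X)$, so the genus is finite.

If $R$ is constant, these ends are admissible, because they have finite volume. Since $\rho\le d(x,\cdot)\to0$, Proposition 6 applies to $g$ itself. ∎

**Proof of Corollary D.** Linear cutoffs on the annuli $2^k\le d(o,\cdot)\le2^{k+1}$ have $\int|\nabla\varphi_k|^4\le Ck^3$. Combine them with the weights used in (P). The resulting function has
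$$\int|\nabla\varphi|^4\le C\Lambda^{-4}\sum_{k=m}^nk^{-4}k^3=C\Lambda^{-3}.$$
So every end is parabolic. Apply Theorem A to each end and patch the conformal factors. Sharpness is shown below. ∎

## 8. Examples

We use the following observation twice. Take an infinite cyclic cover of a closed four-manifold of positive scalar curvature. It has bounded geometry and $R\ge c>0$, so $Y>0$. It has linear volume growth, so its two ends are parabolic.

**Only condition 1 fails.** LeBrun [L] constructed half-conformally flat, hence Bach-flat, metrics on $(S^1\times S^3)\#\mathbb{CP}^2$. They are conformal to
$$\operatorname{sech}^2(d)\,\big(Vg_{\mathbb H^3}+V^{-1}\theta^2\big).$$
Here $V\ge1$ and $\theta$ are the potential and connection form of the hyperbolic ansatz over $\mathbb H^3/\mathbb Z$, and $d$ is the distance to the axis. This representative has scalar curvature $6/V\ge0$, so the conformal class contains a metric of positive scalar curvature. The universal cover is an infinite cyclic cover, and it has genus $0$. The signature forces $W\not\equiv0$, so its ends have infinite Weyl energy.

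**Only condition 2 fails.** The Taub–NUT metric on $\mathbb R^4$ is Ricci-flat, with curvature in $L^2$ and cubic volume growth. Its end is parabolic and has genus $0$. No tail has $Y>0$, since that would force Euclidean volume growth.

**Only condition 3 fails.** Take the flat shell $\{1<|z|\le2\}$.

**Only condition 4 fails.** Let $Q$ be $S^1\times S^3$ or $\mathbb{RP}^4$. Then $(S^1\times S^3)\#Q$ has a conformally flat metric of positive scalar curvature [SY]. Unwrap the first circle. Every tail of the cover contains infinitely many summands $Q$, so it has infinite genus. For $Q=\mathbb{RP}^4$ the cover has vanishing real $b_1$. So $\mathbb Z/2$ coefficients are needed in the nonorientable case.

**The second alternative in Theorem B(a).** On $\{1<|z|\le2\}$, the metric $(1-|z|^{-2})^2g_0$ is scalar-flat and conformally flat, and it satisfies a Sobolev inequality. Its completion adds a single point, and balls about that point have volume comparable to $s^{5/2}$. So some volume hypothesis is necessary even when the singular set is one point.

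**The second alternative in Theorem B(b).** The product $\mathbb H^2\times S^2$ is complete, scalar-flat and simply connected, and it has one end. It is conformal to $S^4\setminus S^1$, so $W=0$ and a Sobolev inequality holds. Its volume grows exponentially.

**Sharpness in Corollary D.** Take a smooth metric $ds^2+f(s)^2g_{S^3}$ on $\mathbb R^4$ with $f(s)=s(\log s)^{1+\eta}$ for large $s$, where $\eta>0$. It is complete, with volume growth $s^4(\log s)^{3+3\eta}$. Since $\int^\infty ds/f<\infty$, it is conformal to a Euclidean ball. So all the other hypotheses hold, but its end is not parabolic and hence not conformally removable.

The constant $\varepsilon$ in Theorem B comes from a compactness argument, and we do not determine its optimal value.
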